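\documentclass[11pt,reqno]{article}
\usepackage[UKenglish]{babel}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
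\newcommand{\cO}{\mathcal{O}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Almost Sure Well-Posedness for Incompressible Neo-Hookean Elastodynamics
with H\"older Continuous Gaussian Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove \emph{almost sure local well-posedness} of incompressible neo-Hookean
elastodynamics, on the torus of any dimension $d\geq2$, for stationary Gaussian
initial velocities of any regularity $\alpha>1/2$. The deterministic results of
\cite{ES86,AK23,Zha24a} all need more than $d/2$ derivatives, which is the scaling
exponent. Our velocities need not be Lipschitz, and uniqueness is unconditional: it
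holds among all weak solutions whose velocity and deformation gradient are H\"older
continuous with an exponent above $1/2$. The proof rests on an energy estimate
controlled by this H\"older norm alone, obtained by a gauge transform, and on
pointwise bounds obtained from Gaussian concentration and stationarity.

\bigskip
\noindent{\sc Keywords and phrases.}
Incompressible elasticity, random initial data, supercritical regularity,
unconditional uniqueness, wave maps, concentration of measure.

\noindent{\sc MSC 2020.} 35Q74, 74B20, 35R60, 35A02.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the Cauchy problem, with rough random data, for the motion of an
incompressible neo-Hookean elastic medium,
\begin{equation}\label{eq:main}
  \partial_t^2X-\Delta X+(\nabla p)(t,X)=0,\qquad \det\nabla X=1 .
\end{equation}
Here $X(t,a)=a+y(t,a)$ is the position at time $t$ of the material point
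$a\in\TT^d=\RR^d/\ZZ^d$, the displacement $y$ is periodic, $d\geq2$, and $p$ is the
pressure. The velocity $u$ and the columns $F_j$ of the deformation gradient, defined
by $u(t,X)=\partial_tX$ and $F_j(t,X)=\partial_jX$, solve the quasilinear system
\begin{equation}\label{eq:euler}
\begin{gathered}
  \partial_tu+u\cdot\nabla u+\nabla p=\sum_{j=1}^dF_j\cdot\nabla F_j,\qquad
  \partial_tF_j+u\cdot\nabla F_j=F_j\cdot\nabla u,\\
  \dv u=\dv F_j=0 .
\end{gathered}
\end{equation}
We show that if the medium is initially undeformed and $u(0)$ is a stationary Gaussian
field with $\alpha>1/2$ derivatives, then \eqref{eq:main} almost surely has a unique
local solution. This solution keeps the H\"older regularity of the data and is the
limit of smooth solutions. The exponent $1/2$ does not depend on the dimension.

The classical local theory requires $(u,F)\in H^s$ with $s>d/2+1$, so that the velocity
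is Lipschitz, \cite{Sch85,ES86}. Small, smooth and localised data on $\RR^3$ and
$\RR^2$ give global solutions, \cite{ST07,Lei16}. Andersson and Kapitanski \cite{AK23}
lowered the local threshold to $s>7/4$ for $d=2$ and $s>2$ for $d=3$, under additional
assumptions on the vorticities. Zhang \cite{Zha24a} identified a null form of wave map
type in \eqref{eq:main} and reached $s>d/2$ on $\RR^2$ and $\RR^3$, at least for small
data. Related results for magnetohydrodynamics are in \cite{Zha24b,Gia26}. The
symmetry $X\mapsto L^{-1}X(Lt,La)$ makes $s=d/2$ critical, and we know of no earlier
well-posedness result for \eqref{eq:main} below this exponent.

H\"older norms are subcritical for the same symmetry. They are of little use for
arbitrary data, since waves in two or more dimensions can focus, see
Rem.~\ref{rem:necessary}. A linear wave with stationary Gaussian data does not focus.
The problem is to show that the same is true of the nonlinear solution, and that a
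H\"older bound far below the Lipschitz class is enough to control it.

\paragraph*{Context and Applications}
Following Bourgain \cite{Bou96} and Burq and Tzvetkov \cite{BT08}, random data have
been used to solve many semilinear dispersive equations at supercritical regularity.
We refer to \cite{DNY23} for an overview, to \cite{Bri21} for a wave equation with a
derivative nonlinearity, and to \cite{BLS24} for one-dimensional wave maps. These
works expand the solution in the random data, which is difficult for quasilinear
equations because the iteration loses derivatives. The same difficulty arises in wave
turbulence. There, Deng, Ionescu and Pusateri \cite{DIP25} control smooth random water
waves on a large torus by pairing an energy estimate that depends on an $L^\infty$-type
norm with a probabilistic bound for that norm, see also \cite{Lu26}. We divide the
problem in the same way, but our pointwise bound uses no expansion. A consequence for
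large tori is given in Rem.~\ref{rem:large_box}.

\subsection{Main Result}

We write $\partial y=(\partial_ty,\nabla y)$. A \emph{$\cC^\gamma$ solution} is a weak
solution of \eqref{eq:main} with $\partial y\in L^\infty([0,T];\cC^\gamma)$. The precise
meaning is given in Def.~\ref{def:solution}, and the remaining notation in
Sec.~\ref{subsec:notation}.

\begin{theorem}[Almost Sure Well-Posedness of \eqref{eq:main}]\label{thm:main}
Let $d\geq2$, $\alpha\in(1/2,1]$ and $\Lambda>0$. Let $u_0$ be a centred,
divergence-free Gaussian vector field on $\TT^d$ whose law is translation invariant,
and assume that
\begin{equation}\label{eq:spectrum}
  \EE|\hat u_0(\xi)|^2\leq\Lambda^2\langle\xi\rangle^{-d-2\alpha},\qquad \xi\in\ZZ^d .
\end{equation}
Then almost surely there is a time $T>0$ such that the following hold for every
$\gamma\in(1/2,\alpha)$.
\begin{enumerate}
\item[(i)] Equation \eqref{eq:main} has exactly one $\cC^\gamma$ solution on $[0,T]$
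with $y(0)=0$ and $\partial_ty(0)=u_0$.
\item[(ii)] The smooth solutions $y^N$ with $y^N(0)=0$ and Fourier truncated velocity
$\partial_ty^N(0)=\Pi_Nu_0$ all exist on $[0,T]$, and $\partial y^N\to\partial y$ in
$C([0,T];\cC^\gamma)$ as $N\to\infty$.
\end{enumerate}
Moreover, for every $\varepsilon>0$ there is $T_0=T_0(d,\alpha,\Lambda,\varepsilon)>0$
such that one can take $T=T_0$ with probability at least $1-\varepsilon$.
\end{theorem}
\begin{proof}
Existence and convergence are proved in Thm.~\ref{thm:existence}, and uniqueness in
Thm.~\ref{thm:stability}.
\end{proof}

The uniqueness statement involves no probability. It is part of the following result,
which allows arbitrary initial deformations.

\begin{theorem}[Uniqueness and Continuation above $1/2$]\label{thm:det}
Let $d\geq2$ and $\gamma\in(1/2,1)$. Two $\cC^\gamma$ solutions of \eqref{eq:main} with
the same initial data coincide. A smooth solution can be continued for as long as
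$\|\partial y(t)\|_{\cC^\gamma}$ remains bounded.
\end{theorem}
\begin{proof}
This is contained in Thm.~\ref{thm:stability}.
\end{proof}

\begin{remark}[Roughness of the Data]
The model case of \eqref{eq:spectrum} is the field whose covariance is
$\langle\xi\rangle^{-d-2\alpha}$ times the Leray projection. Almost surely it does not
belong to $H^\alpha$, so it is neither Lipschitz nor in the critical space $H^{d/2}$.
By the Cameron--Martin theorem, (i) and (ii) remain true for this field after adding
any deterministic divergence-free field in $H^{\alpha+d/2}$.
\end{remark}

\begin{remark}[Randomness is Needed]\label{rem:necessary}
Thm.~\ref{thm:main} fails for general data in $\cC^\alpha$ with $\alpha<1$. Take $d=3$
and $u_0=(0,0,f(a_1,a_2))$. By Thm.~\ref{thm:det}, the displacement of a $\cC^\gamma$
solution with $\gamma>1/2$ is independent of $a_3$. Then $\partial_3p=0$, and so
$\partial_ty_3=\cos(t|\nabla|)f$. For small fixed $t>0$, the norm of
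$P_K\cos(t|\nabla|)$ on $L^\infty(\TT^2)$ is of order $K^{1/2}$, see \cite{Miy80}. The
uniform boundedness principle gives $f\in\cC^\alpha$ and times $t_n\downarrow0$ with
$\cos(t_n|\nabla|)f\notin\cC^{1/2}$. For this datum there is no $\cC^\gamma$ solution,
for any $\gamma>1/2$, on any time interval.
\end{remark}

\begin{remark}[Large Tori]\label{rem:large_box}
On a torus of side $L\geq1$, consider a stationary Gaussian velocity whose mode of
frequency $\xi/L$ has variance $\epsilon^2L^{-d}\phi(\xi/L)$, where $\phi$ is a fixed
Schwartz function. If $L=\epsilon^{-1/\alpha}$, rescaling to the unit torus gives
\eqref{eq:spectrum} with $\Lambda$ independent of $\epsilon$. By Thm.~\ref{thm:main}
and Thm.~\ref{thm:det}, the solution stays smooth up to time $c\,\epsilon^{-1/\alpha}$,
with a probability that tends to one as $c\to0$, uniformly in $\epsilon$. The exponent
$1/\alpha$ can be taken arbitrarily close to $2$.
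\end{remark}

\begin{remark}[The Exponent $1/2$]
The value $1/2$ is the limit of our argument, see \eqref{eq:A_bound}. We do not claim
that it is optimal in either theorem. The proof also uses the neo-Hookean form of the
stored energy, through the constant coefficients of $\partial_t^2-\Delta$ in
\eqref{eq:main}.
\end{remark}

\subsection{Overview of the Proof}

Eliminating the pressure turns \eqref{eq:main} into a wave map equation with values in
the volume-preserving diffeomorphisms,
\begin{equation}\label{eq:intro_wave}
  \Box y=\Gamma(y)[\partial^\mu y,\partial_\mu y].
\end{equation}
The symmetric bilinear map $\Gamma(y)$ is an explicit singular integral. The null
structure is the one observed in \cite{Zha24a}. The smooth dependence of the pressure
term on the Lagrangian map goes back to Ebin and Marsden \cite{EM70}.

\subsubsection*{Deterministic estimate}
The operator $\Gamma(y)[g,\cdot\,]$ is bounded on H\"older spaces when $g$ has slightly
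more than one derivative. In \eqref{eq:intro_wave} we have $g=\partial_\mu y$, which
has about half a derivative. We remove this term by a gauge transform, following an
idea of Tao for wave maps, \cite{Tao01,Tao04}. Let $y_\ell$ be the mollification of
$y$ at scale $\ell$, and let $U$ be the parallel transport along the curve
$\ell\mapsto y_\ell$. Then $U\partial y$ solves a first order system with constant
coefficients. Its source is quadratic in the derivatives of $\nabla y_\ell$,
integrated over $\ell$. As for a Young integral \cite{You36}, the integral converges
when the H\"older exponent exceeds $1/2$. Energy estimates that share one derivative
between two factors in this way are known for other quasilinear equations, see
\cite{AIT24}.

We carry out this argument for a family of solutions depending on a parameter. The
result, Prop.~\ref{prop:tame}, bounds differences and derivatives in the parameter, in
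an $L^2$-based norm. Its constant depends on the solutions only through
$\|\partial y\|_{\cC^\gamma}$.

\subsubsection*{Pointwise estimate}
It remains to bound the part $P_K\partial y(t,a)$ of frequency $K$ by roughly
$K^{-\alpha}$. Sobolev embedding would lose a factor $K^{d/2}$. We condition instead
on the modes of $u_0$ of frequency at most $M=K^{1-\kappa}$, for small $\kappa$.

Each remaining mode has size at most $M^{-\alpha-d/2}$. By the difference estimate,
$P_K\partial y(t,a)$ is a Lipschitz function of the normalised modes, with constant
about $(K/M)^{d/2}M^{-\alpha}$. Gaussian concentration therefore controls its
fluctuation. For the conditional mean we use stationarity: translating the mean in
space is the same as translating only the low modes of the data. Taking that
translation as the parameter in Prop.~\ref{prop:tame}, we find that each derivative of
the mean costs a factor $M$. Its part of frequency $K$ is thus negligible.

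Bounding fluctuations by sensitivity to the noise, and means by stationarity, is
familiar from stochastic homogenisation and singular SPDEs, \cite{GO11,LOTT24}. Energy
estimates in an added phase variable are used in nonlinear geometric optics,
\cite{JMR95}. In our setting both bounds are available only on the event that the
H\"older norm is controlled. We define this event so that it is invariant under
separate translations of the dyadic blocks of $u_0$. Stationarity then survives
restriction to the event, and a continuity argument in time closes the proof.

\subsection{Notation}\label{subsec:notation}
\begin{itemize}
\item We write $A\lesssim B$ if $A\leq CB$. The parameters on which $C$ may depend are
given in each statement or at the start of its proof. We set
$\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $\II=[-1/2,1/2]^d$.
\item Greek indices run from $0$ to $d$ and are summed when repeated. We set
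$\partial^0=\partial_0=\partial_t$ and $\partial^j=-\partial_j$, so that
$\Box=\partial^\mu\partial_\mu=\partial_t^2-\Delta$.
\item For $h\in\RR^d$ we set $\tau_hf(a)=f(a-h)$ and $\delta_hf=f-\tau_hf$.
\item For $N\in\NN$, $\Pi_N$ is the Fourier projection onto $|\xi|\leq N$. For
$K\in\{1,2,4,\dots\}$, $P_K$ is the usual smooth Littlewood--Paley block, with $P_1$
containing the zero mode.
\item For $\sigma\in(0,1)$ we use the H\"older and Nikolskii norms
\[
  \|f\|_{\cC^\sigma}=\sup_KK^\sigma\|P_Kf\|_{L^\infty},\qquad
  \|f\|_{\cB^\sigma}=\|f\|_{L^2}+\sup_{h\neq0}|h|^{-\sigma}\|\delta_hf\|_{L^2}.
\]
The first is equivalent to the classical H\"older norm. Both $\cC^\sigma$ and
$H^\sigma$ embed in $\cB^\sigma$, and Fourier multipliers bounded by $1$ are
contractions of $\cB^\sigma$. For $K\geq2$, Bernstein's inequality gives
\begin{equation}\label{eq:bernstein}
  \|P_Kf\|_{L^\infty}\lesssim K^{d/2-\sigma}\|f\|_{\cB^\sigma},\qquad
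  \|P_Kf\|_{L^\infty}\lesssim K^{d/2-k}\|\nabla^kf\|_{L^2}.
\end{equation}
\item $\cL(V)$ is the space of bounded operators on a Banach space $V$.
\end{itemize}

\section{Preliminaries}

This section contains the classical local theory, the function spaces and singular
integrals used in Sec.~\ref{sec:det}, and two facts on Gaussian measures.

\subsection{Smooth Solutions}
Apart from the pressure, \eqref{eq:euler} is a symmetric hyperbolic system, and the
energy method applies as it does for the Euler equations. We use the following standard
consequences, see \cite{Sch85,ES86} and \cite[Ch.~16--17]{Tay11}.

\begin{proposition}\label{prop:classical}
Let $y(0)$ be smooth with $\det\nabla X(0)=1$, and let $u(0)$ be smooth and
divergence-free. Then \eqref{eq:main} has a unique smooth solution on a maximal
interval $[0,T^*)$. If $T^*<\infty$, then some Sobolev norm of $\partial y$ is
unbounded on $[0,T^*)$. If the data depend smoothly on finitely many parameters, then
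$T^*$ is lower semicontinuous in them, and the solution is jointly smooth in time,
space and the parameters.
\end{proposition}

The problem is translation invariant: if $y$ is a solution, so is $y(t,\cdot+\theta)$.

\subsection{Families of Functions}\label{subsec:families}
A \emph{family} is a continuous function $f(\theta,a)$ on $\Theta\times\TT^d$, with
values in a Euclidean space. We consider two parameter sets, each with a Hilbertian
seminorm:
\begin{enumerate}
\item[(a)] $\Theta=\{0,1\}$ and $\fn(f)=\|f(1,\cdot)-f(0,\cdot)\|_{L^2(\TT^d)}$;
\item[(b)] $\Theta=\TT^d$ and $\fn(f)=\|\nabla_\theta^kf\|_{L^2(\Theta\times\TT^d)}$,
for a fixed $k\in\NN$.
\end{enumerate}
In case (a) we put $k=1$. The operators $\nabla$, $\tau_h$ and $\delta_h$ always act
on the variable $a$. In both cases
\begin{equation}\label{eq:moser}
  \fn(fg)\leq C\big(\|f\|_{L^\infty}\fn(g)+\|g\|_{L^\infty}\fn(f)\big),\qquad
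  \fn(\Psi(f))\leq C\big(\|\Psi\|_{C^k},\|f\|_{L^\infty}\big)\,\fn(f).
\end{equation}
This is clear in case (a). In case (b) these are Moser's inequalities
\cite[Ch.~13, \S3]{Tay11} in the variable $\theta$, squared and integrated in $a$.

Given a weight $\lambda>0$ and $\sigma\in(0,1)$, we define
\begin{gather*}
  \|f\|_{\cA}=\|f\|_{L^\infty}+\lambda\,\fn(f),\qquad
  \|f\|_\sigma=\|f\|_{\cA}+\sup_{h\neq0}|h|^{-\sigma}\|\delta_hf\|_{\cA},\\
  \fn_\sigma(f)=\fn(f)+\sup_{h\neq0}|h|^{-\sigma}\fn(\delta_hf).
\end{gather*}
Let $\cA$ and $\cA^\sigma$ be the Banach spaces given by the first two norms. Their
topologies do not depend on $\lambda$, and
\begin{equation}\label{eq:compare}
  \lambda\,\fn_\sigma(f)\leq\|f\|_\sigma
  \leq C\sup_\theta\|f(\theta,\cdot)\|_{\cC^\sigma}+\lambda\,\fn_\sigma(f).
\end{equation}
By \eqref{eq:moser}, both spaces are algebras. Composition with a function $\Psi$ maps
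bounded sets of either space to bounded sets, with a bound that depends on
$\|\Psi\|_{C^{k+1}}$. For $\cA^\sigma$ this follows from
$\delta_h\Psi(f)=\int_0^1\nabla\Psi(f-r\delta_hf)\dd r\,\delta_hf$. \emph{All these
constants are independent of $\lambda$.} Finally, for $h\in\II$ and $0<\eta<\sigma<1$,
\begin{equation}\label{eq:increments}
\begin{gathered}
  \|\delta_hg\|_\eta\lesssim|h|\,\|\nabla g\|_\eta,\qquad
  \|\delta_hg-\nabla g\,h\|_{\cA}\lesssim|h|^{1+\eta}\|\nabla g\|_\eta,\\
  \|\delta_hf\|_\eta\lesssim|h|^{\sigma-\eta}\|f\|_\sigma .
\end{gathered}
\end{equation}
The first two bounds follow from $\delta_hg=\int_0^1\tau_{rh}\nabla g\,h\dd r$, and the
third from $\|\delta_{h'}\delta_hf\|_{\cA}\leq2\min\{|h|,|h'|\}^\sigma\|f\|_\sigma$.

\subsection{Singular Integrals}
Let $\cK$ be the convolution kernel of $\nabla\Delta^{-1}$ on $\TT^d$. It is periodic
and smooth off $\ZZ^d$, and near the origin it differs from $\cK_0(x)=c_dx/|x|^d$ by a
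smooth function. For $m\geq0$ and $\RR^d$-valued families we set
\begin{equation}\label{eq:Q}
  \sQ_m(y)[g_1,\dots,g_m]f
  =\int_{\II}\n|^{-d-m}|h|^{m-1}|h|^{2(\sigma-\eta)}$. This is integrable when
$\sigma-\eta>1/2$.

For (iii), the fundamental theorem of calculus under the integral sign gives
\eqref{eq:ftc} pointwise. By (i) and Minkowski's inequality, $\sQ_m$ is locally
Lipschitz in $y$ for every $m$. Inserting this for $\sQ_{m+1}$ in \eqref{eq:ftc} shows
that $\sQ_m$ is differentiable with derivative $\sQ_{m+1}$.
\end{proof}

\end{document}
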